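\documentclass[10pt,twoside]{siamltex}
\usepackage{amsmath,amssymb}
\usepackage[section]{algorithm}
\usepackage{algorithmic}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\G}{\mathcal G}
\newcommand{\e}{\varepsilon}
\newcommand{\qi}{\mathbf i}
\newcommand{\qj}{\mathbf j}
\newcommand{\qk}{\mathbf k}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\skw}{\operatorname{skew}}

\title{A matrix-algebraic Solovay--Kitaev algorithm with near-optimal exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We give a polynomial-time algorithm that approximates any single-qubit unitary to $n$ bits by gates from an arbitrary finite, inverse-closed, universal set. It uses $O(n^{1.1375})$ gates, which improves on Kuperberg's exponent $1.44042\ldots$. If the CNOT gate is also available, then for every $\delta>0$ it uses $O(n^{1+\delta})$ gates and $O(\log(1/\delta))$ borrowed qubits. No exponent below $1$ is possible. Both bounds come from iterations that cancel the blocks of a matrix in turn.
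\end{abstract}

\begin{keywords}
Solovay--Kitaev theorem, gate synthesis, word maps, Baker--Campbell--Hausdorff series, spin group, almost laws
\end{keywords}

\begin{AMS}
15A16, 15B10, 20F69, 22E15, 68Q12, 81P65
\end{AMS}

\section{Introduction}
Let $\G\subset SU(2)$ be a finite set that is closed under inversion and generates a dense subgroup. To \emph{compile} a target $g\in SU(2)$ to $n$ bits means to find a product of elements of $\G$ within distance $2^{-n}$ of $g$. There are only exponentially many products of a given length, so some targets require $\Omega(n)$ factors. The Solovay--Kitaev theorem \cite{Kitaev,DN} states that $O(n^\alpha)$ factors suffice, for an absolute constant $\alpha$, and that they can be found in time polynomial in $n$.

This theorem makes the theory of quantum computation independent of the choice of gates, and $\alpha$ measures the price of changing them. How close an efficient algorithm can come to the linear lower bound is a long-standing question, see \cite[Appendix 3]{NC}.

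\paragraph{Original contribution}
We prove two bounds, both valid for every such $\G$ and both attained in polynomial time (Theorem \ref{thm:main}).
\begin{itemize}
\item On a single qubit, one can take $\alpha=\log 2/\log\tau=1.13746\ldots$, where $\tau$ is the real root of $x^3=x^2+x+1$.
\item In circuits built from $\G$ and CNOT gates, one can take any $\alpha>1$. The circuit borrows a constant number of other qubits, which may be in any state and are restored up to the overall error. In this model, the infimum of the possible exponents is therefore $1$.
\end{itemize}

Our iterations resemble Zimmermann's algorithm for the Riemannian logarithm on the Stiefel manifold \cite{Z}. It updates a matrix by $V\mapsto VW$, where $W$ cancels one block $C$ of $\log V$ to first order. The Baker--Campbell--Hausdorff (BCH) series shows that the new block is a \emph{product} of old blocks, namely $\frac1{12}(BB^TC+CBB^T)+\cdots$. There, $B$ has a fixed size and the convergence is linear. We let several blocks take turns, so that a block which is already very small multiplies the others. Each update doubles the number of gates and almost doubles the number of correct digits.

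\paragraph{Comparison with previous work}
The classical exponents are $3.97$ \cite{DN} and $3+\delta$ \cite{KSV}. The best exponent known to us for general gate sets is Kuperberg's $1.44042\ldots+\delta$ \cite{Kup}. It rests on the Fibonacci-type commutator words of Elkasapy and Thom \cite{ET,E}. Kuperberg's theorem covers all connected semisimple Lie groups, whereas we treat qubits. Length $O(n)$ is known for arithmetic gate sets such as Clifford+$T$ \cite{KMM,RS}. For gates with algebraic entries, words of length $O(n)$ exist by \cite{HRC,BG}, but that argument gives no efficient algorithm. The recent paper \cite{EM} concerns a different cost, the net search at the base of the recursion.

Several of our ingredients are borrowed. The reduction in Theorem \ref{thm:reduction} is Kuperberg's ``zigzag golf'', of which we prove the version that we need. The update $V\mapsto VPVP^{-1}$ with a Pauli gate $P$ is the spin echo, which is iterated in \cite{KL,SCHL}. Related recursions occur in fixed-point search \cite{Grover}. The half-turn symmetries of two-generator groups are classical \cite{Goldman}, and so is the Jordan--Wigner transformation \cite{JW}. What is new here are the iterations \eqref{eq:itI} and \eqref{eq:itII}, which need no Pauli gates in $\G$, and the resulting exponents.

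\paragraph{Transition to multi-qubit circuits}
Every unitary on finitely many qubits is a product of CNOT and single-qubit gates \cite{Barenco}, and errors add along a product. Hence a circuit of $M$ such gates can be rewritten to accuracy $\e$ with $O(M\log^{1+\delta}(M/\e))$ gates from $\G\cup\{\mathrm{CNOT}\}$. If the circuit is wider than a constant that depends only on $\delta$, then no additional qubits are needed.

\paragraph{Organization}
Section \ref{sec:rep} represents gates as rotations. Section \ref{sec:alg} derives the algorithm and the two iterations, and Section \ref{sec:conv} proves the main theorem. Section \ref{sec:ex} gives examples and an application to almost laws. Section \ref{sec:concl} lists what remains open.

\paragraph{Notational specifics}
The norm $\|\cdot\|$ is the operator $2$-norm, and $\skw(A)=\frac12(A-A^T)$. A \emph{universal gate set} in a compact group is a finite, inverse-closed subset that generates a dense subgroup. A \emph{word} is a formal product of gates, its \emph{length} is the number of factors, and the same symbol denotes its value. We assume that the entries of the gates and of the target are available to $m$ bits in time polynomial in $m$. Constants may depend on the gate set and on the number of qubits, but never on the target or on $n$.

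\section{Qubit gates in matrix representation}
\label{sec:rep}
Fix $k\ge1$ qubits and put $d=2k+1$. Let $\sigma^x_q,\sigma^z_q$ be the Pauli matrices on qubit $q$, and set
\[
h_1=\sigma^z_1,\qquad h_{2q}=\sigma^x_q\quad(1\le q\le k),\qquad h_{2q+1}=\sigma^z_q\sigma^z_{q+1}\quad(1\le q<k).
\]
Two of these operators anticommute if their indices are adjacent, and commute otherwise. Define
\[
\gamma_1=\sigma^x_1\cdots\sigma^x_k,\qquad \gamma_{a+1}=i\gamma_ah_a\quad(1\le a\le 2k).
\]
By induction, $\gamma_a$ is Hermitian and unitary, anticommutes with $h_{a-1}$ and $h_a$ (where defined), and commutes with all other $h_b$. For $a<b$, the operator $\gamma_b$ is a multiple of $\gamma_ah_a\cdots h_{b-1}$ and thus anticommutes with $\gamma_a$.

The operators $\exp(t\gamma_a\gamma_b)$, $a\ne b$, $t\in\R$, therefore generate a copy $K$ of $\mathrm{Spin}(d)$. Conjugation on the real span of the $\gamma_a$ defines a surjective homomorphism $\pi:K\to SO(d)$ with kernel $\{\pm I\}$, see \cite[Ch.~I]{LM}. For $k=1$ we have $K=SU(2)$.

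If a rotation has angles $\theta_1,\dots,\theta_k$, then one of its two preimages is within $\frac12\sum|\theta_q|$ of $I$. This gives
\begin{equation}\label{eq:lift}
\min_\pm\|x\pm y\|\le k\,\|\pi(x)-\pi(y)\|\qquad(x,y\in K).
\end{equation}

\begin{lemma}\label{lem:JW}
For $a=1,\dots,d-2$ there is an embedding $j_a:SU(2)\to K$ with the following properties.
\begin{enumerate}
\item[(i)] $j_a(g)$ is the gate $g$ on one qubit, conjugated by at most one CNOT gate, and $j_1(g)=g\otimes I$.
\item[(ii)] $\pi j_a$ is a double cover of the group $SO(3)$ that acts on the coordinates $a,a+1,a+2$.
\end{enumerate}
If $\G$ is a universal gate set in $SU(2)$, then $\G_d:=\bigcup_a\pi j_a(\G)$ is a universal gate set in $SO(d)$.
\end{lemma}
\begin{proof}
The preimage of the group in (ii) has the Lie algebra generated by $\gamma_a\gamma_{a+1}=ih_a$ and $\gamma_{a+1}\gamma_{a+2}=ih_{a+1}$. For $a=1$ this is the algebra $\mathfrak{su}(2)$ of the first qubit. For $a>1$, the pair $\{h_a,h_{a+1}\}$ is $\{\sigma^x_q,\sigma^z_q\sigma^z_{q'}\}$ with $q'=q\pm1$. It arises from $\{\sigma^x_q,\sigma^z_q\}$ by conjugation with the CNOT gate that has control $q'$ and target $q$. This proves (i) and (ii). The closed group generated by $\G_d$ contains all rotations of adjacent coordinates, and these generate $SO(d)$.
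\end{proof}

It thus suffices to compile in $SO(d)$ with $d$ odd. We will often use that, for orthogonal $s$,
\begin{equation}\label{eq:skew}
\|s-I-\skw(s)\|=\tfrac12\|(s-I)^T(s-I)\|=\tfrac12\|s-I\|^2 .
\end{equation}
In particular, $\skw(s)$ agrees with $\log s$ to first order.

\section{Derivation of the compiling algorithm}
\label{sec:alg}
Suppose that a word $V$ approximates the target $g$. We improve it to $VW$, where $W$ cancels the logarithm of the residual $V^{-1}g$ to first order. The factor $W$ is a product of conjugates of one word $s$ that is about as close to $I$ as the residual. The conjugating words need only a small fraction of the final precision, so the cost is dominated by $s$. The following notion describes the required supply of such words.

\begin{definition}\label{def:ladder}
A \emph{ladder of exponent $\alpha$} for a gate set in $SO(d)$ consists of an unbounded sequence of integers $D_\ell$, with $D_0=1$ and $D_\ell\le D_{\ell+1}\le2D_\ell$, and of words $s_{\lambda,\ell}$ for all integers $\lambda\ge\lambda_0$ and $\ell\ge0$, such that
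\begin{equation}\label{eq:ladder}
2^{-(\lambda+4)D_\ell}\le\|s_{\lambda,\ell}-I\|\le2^{-(\lambda-4)D_\ell}.
\end{equation}
For each fixed $\lambda$, the word $s_{\lambda,\ell}$ must have length $O(D_\ell^\alpha)$. Both this word and $D_\ell$ must be computable in time polynomial in $D_\ell$.
\end{definition}

Let a ladder of exponent $\alpha>1$ be given. Put $N=4d(d-1)$ and fix a rational $\beta\in(0,\frac15]$ with
\begin{equation}\label{eq:kappa}
\kappa:=(1-\beta/2)^\alpha+2N(4\beta)^\alpha<1 .
\end{equation}
This holds for all small $\beta$, because $(1-\beta/2)^\alpha\le1-\beta/2$ and $\beta^\alpha=o(\beta)$.

Fix an integer $\Lambda\ge\max\{\lambda_0+4,\,9/\beta\}$. For an integer $m\ge\Lambda$, let $\ell$ be maximal with $\Lambda D_\ell\le m$, and put $\lambda=\lfloor m/D_\ell\rfloor-4$. Then $m<2\Lambda D_\ell$, so that $\lambda_0\le\lambda\le2\Lambda$. Moreover,
\[
(\lambda+4)D_\ell\le m,\qquad(\lambda-4)D_\ell>m-9D_\ell\ge(1-\beta)m .
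\]
Only finitely many values of $\lambda$ occur. Hence there is a constant $C$ such that the word $s(m):=s_{\lambda,\ell}$ satisfies
\begin{equation}\label{eq:step}
2^{-m}\le\|s(m)-I\|\le2^{-(1-\beta)m},\qquad \operatorname{length}s(m)\le Cm^\alpha .
\end{equation}
Finally, fix a large constant $n_0$ and a finite table of words that forms a $2^{-n_0-1}$-net of $SO(d)$.

\begin{algorithm}
\caption{$\mathrm{Compile}(g,n)$}
\label{alg:compile}
\begin{algorithmic}[1]
\REQUIRE target $g\in SO(d)$, precision $n\ge1$
\IF{$n\le n_0$}
\STATE return a word from the table within $2^{-n_0}$ of $g$
\ENDIF
\STATE $m:=\lceil(1-\beta)n\rceil$, \ $t:=\lceil3\beta n\rceil$
\STATE $V:=\mathrm{Compile}(g,m+d)$, \ $Z:=\skw(V^{-1}g)$ \hfill\COMMENT{residual}
\STATE $s:=s(m)$, \ $Y:=\skw(s)$ \hfill\COMMENT{word from the ladder}
\STATE find $p_\nu\in SO(d)$, $\eta_\nu=\pm1$ with $\|Z-\sum_{\nu=1}^N\eta_\nu p_\nu Yp_\nu^T\|\le2^{-n-1}$
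\STATE $c_\nu:=\mathrm{Compile}(p_\nu,t)$ for $\nu=1,\dots,N$
\STATE $W:=\prod_{\nu=1}^Nc_\nu s^{\eta_\nu}c_\nu^{-1}$ \hfill\COMMENT{correction}
\ENSURE the word $VW$
\end{algorithmic}
\end{algorithm}

\begin{theorem}\label{thm:reduction}
Let $d\ge3$ be odd, and let a universal gate set in $SO(d)$ have a ladder of exponent $\alpha>1$. If $n_0$ is large enough, then Alg.~\ref{alg:compile} returns a word of length $O(n^\alpha)$ within distance $2^{-n}$ of $g$.
\end{theorem}
\begin{proof}
Put $\omega=2^{-(1-2\beta)n}$. Choose $n_0$ such that, for all $n>n_0$,
\[
\Lambda\le m,\quad m+d\le(1-\tfrac\beta2)n,\quad t\le4\beta n,\quad N\omega\le1,\quad(2N^2+2N)2^{-\beta n}\le\tfrac12 .
\]
We use induction on $n$, the case $n\le n_0$ being clear.

\emph{Line 7 can be carried out.} By induction, $\|V^{-1}g-I\|\le2^{-m-d}$, so every entry of $Z$ is at most $2^{-m-d}$ in modulus. By \eqref{eq:skew} and \eqref{eq:step}, $\|Y\|\ge2^{-m-1}$. Hence $Y$ has an entry of modulus at least $2^{-m}/(2d)$. Any entry $y$ with $|y|\ge2^{-m}/(4d)$ satisfies
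\[
\frac{|z_{ij}|}{8|y|}\le\frac{d}{2^{d+1}}\le\frac3{16}\quad\text{for all }i,j .
\]
Lemma \ref{lem:split} in the appendix now provides $p_\nu,\eta_\nu$, even with zero error.

\emph{Accuracy.} Both $\|s-I\|$ and $\|V^{-1}g-I\|$ are at most $\omega$. The factors $S_\nu=c_\nu s^{\eta_\nu}c_\nu^{-1}$ satisfy $\|S_\nu-I\|\le\omega$ and $\skw(S_\nu)=\eta_\nu c_\nu Yc_\nu^T$. Expanding their product gives
\[
\Bigl\|W-I-\sum_\nu(S_\nu-I)\Bigr\|\le(1+\omega)^N-1-N\omega\le N^2\omega^2 .
\]
By \eqref{eq:skew}, replacing each $S_\nu-I$ and also $V^{-1}g-I$ by its skew part costs at most $(N+1)\omega^2/2$ in total. Furthermore, $\|c_\nu Yc_\nu^T-p_\nu Yp_\nu^T\|\le2^{1-t}\omega$. Both $\omega^2$ and $2^{-t}\omega$ are at most $2^{-(1+\beta)n}$, since $\beta\le\frac15$. Thus
\[
\|VW-g\|=\|W-V^{-1}g\|\le2N^2\omega^2+2N2^{-t}\omega+2^{-n-1}\le2^{-n}.
\]

\emph{Length.} Let $L(n)$ be the maximal output length over all targets. Then
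\[
L(n)\le L(m+d)+2N\,L(t)+NCn^\alpha .
\]
Choose $C'\ge NC/(1-\kappa)$ larger than all lengths in the table. By induction and \eqref{eq:kappa}, $L(n)\le(\kappa C'+NC)n^\alpha\le C'n^\alpha$.
\end{proof}

\paragraph{Computational costs}
The same induction shows that there are $O(n^\alpha)$ recursive calls. In a call with precision $n$, it suffices to evaluate $Y$ and $Z$ to accuracy $2^{-3n}$. This locates an admissible entry $y$ and determines the quotients $z_{ij}/(8y)$ up to $O(2^{-2n})$. These quotients are the cosines of the plane rotations in Lemma \ref{lem:split}. We replace each point $(\cos\varphi,\sin\varphi)$ by a rational point of the unit circle that has $O(n)$ bits and lies within $O(2^{-2n})$ of it. For large $n_0$, this meets the tolerance in line 7. The new targets $p_\nu$ are then exactly orthogonal rational matrices. Hence the total running time is polynomial in $n$.

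\medskip
It remains to construct ladders. Let $V=\exp(X)$, and split $X=X_++X_-$ into its even and odd blocks under conjugation by an involution $P$. For $W=PVP^{-1}$, the BCH series reads
\[
\log(VW)=2X_+-[X_+,X_-]+\cdots .
\]
As in \cite{Z}, one block is cancelled and is replaced by a product of blocks. We realize such updates in two ways. In both, the products can be written down exactly, so that no series has to be estimated.

\paragraph{The iteration on one qubit}
The gate set need not contain an involution $P$. However, conjugation by $P$ can be performed by renaming letters.

Identify $SU(2)$ with the unit quaternions, and let $a,b$ have the same real part. Then $\im a+\im b$ is orthogonal to $\im a-\im b$. So there are orthonormal pure quaternions $\qi,\qj$ and $\qk=\qi\qj$ such that
\begin{equation}\label{eq:frame}
a=w+x\qi+y\qj,\qquad b=w+x\qi-y\qj,\qquad x,y\ge0 .
\end{equation}
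Conjugation by $\qi$ exchanges $a$ and $b$. Conjugation by $\qk$ inverts both. For a word $v$ in $a^{\pm1},b^{\pm1}$, let $\chi(v)$ be obtained by exchanging the letters $a$ and $b$. Let $\iota(v)$ be obtained by inverting each letter while keeping their order. These words are as long as $v$, and their values are $\qi v\qi^{-1}$ and $\qk v\qk^{-1}$. We define
\begin{equation}\label{eq:itI}
v_0=a^2b,\qquad
v_{\ell+1}=\begin{cases}v_\ell\,\iota(v_\ell),&\ell\text{ even},\\ v_\ell\,\chi(v_\ell),&\ell\text{ odd}.\end{cases}
\end{equation}
The starting word is chosen so that none of its four components vanishes.

\paragraph{The iteration on several qubits}
Let $r\ge3$ and $k=\lfloor3r/2\rfloor$, so that $d\ge3r$. Choose a word $\rho$ over $\G$ whose rotation angle $\theta$ satisfies $\frac12<c<1$, where $c:=2\sin(\theta/2)$. For $i=0,\dots,r-1$, put $\rho_i=\pi j_{3i+1}(\rho)$.

By Lemma \ref{lem:JW}, the $\rho_i$ are words over $\G_d$ that rotate mutually orthogonal planes by the angle $\theta$. Hence
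\[
\rho_i=I+E_iME_i^T,\qquad E_i\in\R^{d\times2},\qquad E_i^TE_j=\delta_{ij}I_2 .
\]
Here $M+I_2$ is the planar rotation by $\theta$, so that $M$ is $c$ times an orthogonal matrix. Starting from a conjugate $u_0$ of $\rho_0$, we define
\begin{equation}\label{eq:itII}
u_{\ell+1}=u_\ell\,\rho_i\,u_\ell^{-1},\qquad
s_\ell=u_\ell\,(\rho_iu_\ell^{-1}\rho_i^{-1}),\qquad i=\ell\bmod r .
\end{equation}
In $s_\ell=u_{\ell+1}\rho_i^{-1}$, the second factor cancels $u_\ell$ except for its coupling to the $i$th plane.

\section{Convergence proof}
\label{sec:conv}
For $r\ge3$, let $\tau_r$ be the positive root of $x^{r-1}=x^{r-2}+\dots+x+1$, and put
\[
\alpha_r=\frac{\log2}{\log\tau_r}.
\]
The roots increase with $r$, start from $\tau_3>1.6$, and satisfy $\tau_r^{r-1}(2-\tau_r)=1$. Hence $1<\alpha_r\le1+O(1.6^{-r})$. We first state the main result. Its proof needs one lemma for each iteration.

\begin{theorem}\label{thm:main}
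Let $\G$ be a universal gate set in $SU(2)$. Given $g\in SU(2)$ and $n\ge1$, the following can be computed in time polynomial in $n$.
\begin{enumerate}
\item[(a)] A word $U$ over $\G$ of length $O(n^{\alpha_4})$, where $\alpha_4=1.13746\ldots$, such that $\min_\pm\|U\pm g\|\le2^{-n}$.
\item[(b)] For each fixed $r\ge3$, a circuit $U$ on $\lfloor3r/2\rfloor$ qubits with $O(n^{\alpha_r})$ gates from $\G\cup\{\mathrm{CNOT}\}$, such that $\min_\pm\|U\pm g\otimes I\|\le2^{-n}$.
\end{enumerate}
In particular, for $0<\delta\le\frac12$, the exponent $1+\delta$ is attained with $O(\log(1/\delta))$ qubits.
\end{theorem}

\begin{remark}{\em
The sign is a global phase, but it can also be prescribed. Since $N$ is even, each correction $W$ lifts to an element of $K$ within $O(\omega)$ of $+I$. For large $n_0$, the sum of these distances over the successive corrections is small. So the output has the correct sign if the initial table word for $g$ has, and this can be arranged by density.}
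\end{remark}

For the first iteration, define integers by $(P_0,Q_0,R_0)=(2,1,1)$ and
\[
P_{\ell+1}=P_\ell+Q_\ell,\qquad Q_{\ell+1}=P_\ell+R_\ell,\qquad R_{\ell+1}=P_\ell .
\]
By induction, $P_\ell\ge Q_\ell\ge R_\ell$ and $R_\ell\le R_{\ell+1}\le2R_\ell$. The sequence $R_\ell$ begins with $1,2,3$ and satisfies $R_{\ell+3}=R_{\ell+2}+R_{\ell+1}+R_\ell$. Therefore $R_\ell\ge\tau_4^{\ell-1}$, and $v_\ell$ has $3\cdot2^\ell\le6R_\ell^{\alpha_4}$ letters.

\begin{lemma}\label{lem:one}
Let $a,b$ be as in \eqref{eq:frame}, with $w>0$ and $x,y\le\e\le\frac1{16}$. Then, for all $\ell\ge0$,
\[
\operatorname{Re}v_\ell\ge\tfrac12,\qquad 2|\im v_\ell|\le(16\e)^{R_\ell}.
\]
If in addition $x,y\ge\e/2$, then $|\im v_\ell|\ge(\e/2)^{R_\ell}$.
\end{lemma}
\begin{proof}
For a unit quaternion $v=t_0+t_1\qi+t_2\qj+t_3\qk$, direct multiplication gives
\begin{align}
v\,(\qk v\qk^{-1})&=(1-2t_3^2)+2t_3\,(t_2\qi-t_1\qj+t_0\qk),\label{eq:echok}\\
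v\,(\qi v\qi^{-1})&=(1-2t_1^2)+2t_1\,(t_0\qi+t_3\qj-t_2\qk).\label{eq:echoi}
\end{align}
Put $w_\ell=\operatorname{Re}v_\ell$. Let $(p_\ell,q_\ell,r_\ell)$ be the moduli of the $(\qk,\qj,\qi)$-components of $v_\ell$ for even $\ell$, and of its $(\qi,\qj,\qk)$-components for odd $\ell$. For both parities, \eqref{eq:echok} and \eqref{eq:echoi} yield
\begin{equation}\label{eq:rec}
p_{\ell+1}=2p_\ell q_\ell,\quad q_{\ell+1}=2p_\ell r_\ell,\quad r_{\ell+1}=2p_\ell|w_\ell|,\quad w_{\ell+1}=1-2p_\ell^2 .
\end{equation}
By \eqref{eq:echoi}, $ab=1-2x^2+2x(w\qi-y\qk)$. Since $a^2=2wa-1$, it follows that
\[
v_0=2w\,ab-b=w(1-4x^2)+x(4w^2-1)\,\qi+y\,\qj-4wxy\,\qk .
\]
Here $w>0.99$, and hence $w_0\ge\frac12$.

Put $\mu=4\e\le\frac14$. We claim that
\[
4p_\ell\le\mu^{P_\ell},\qquad2q_\ell\le\mu^{Q_\ell},\qquad r_\ell\le\mu^{R_\ell}.
\]
This holds for $\ell=0$. It is preserved by \eqref{eq:rec}, because $4p_{\ell+1}=(4p_\ell)(2q_\ell)$, $2q_{\ell+1}=(4p_\ell)r_\ell$ and $r_{\ell+1}\le4p_\ell$. In particular, $p_\ell\le\frac14$ and $w_{\ell+1}\ge\frac12$. Moreover,
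\[
2|\im v_\ell|\le2(p_\ell+q_\ell+r_\ell)\le\tfrac72\mu^{R_\ell}\le(16\e)^{R_\ell}.
\]

Now assume $x,y\ge\nu:=\e/2$. Then $p_0\ge\nu^2$ and $q_0,r_0\ge\nu$. As $w_\ell\ge\frac12$, we have $p_{\ell+1}\ge p_\ell q_\ell$, $q_{\ell+1}\ge p_\ell r_\ell$ and $r_{\ell+1}\ge p_\ell$. By induction, $p_\ell\ge\nu^{P_\ell}$, $q_\ell\ge\nu^{Q_\ell}$ and $r_\ell\ge\nu^{R_\ell}$.
\end{proof}

For the second iteration, define
\[
D_\ell=\begin{cases}1+D_0+\dots+D_{\ell-1}=2^\ell,&0\le\ell<r,\\ D_{\ell-r+1}+\dots+D_{\ell-1},&\ell\ge r.\end{cases}
\]
The sum for $D_{\ell+1}$ consists of $D_\ell$ and of terms that occur in the sum for $D_\ell$. Thus $D_\ell\le D_{\ell+1}\le2D_\ell$. By induction, $D_\ell\ge\tau_r^\ell$, so that $2^\ell\le D_\ell^{\alpha_r}$.

\begin{lemma}\label{lem:many}
Let $0<\e\le\frac12$ and $u_0=f\rho_0f^{-1}$ with $f\in SO(d)$. Suppose that all singular values of the blocks $E_j^TfE_0$, $j=0,\dots,r-1$, lie in $[\e/2,\e]$. Then the matrices in \eqref{eq:itII} satisfy
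\[
(\e/16)^{D_\ell}\le\|s_\ell-I\|\le(2\e)^{D_\ell}\qquad\text{for all }\ell\ge0 .
\]
\end{lemma}
\begin{proof}
Throughout, $i=\ell\bmod r$. Put $V_0=fE_0$ and $V_{\ell+1}=u_\ell E_i$. These matrices have orthonormal columns, and $u_\ell=I+V_\ell MV_\ell^T$. Consider the $2\times2$ blocks $B_{\ell,j}=E_j^TV_\ell$, and let $C_\ell=B_{\ell,i}$ be the block whose turn it is. Then $V_{\ell+1}=E_i+V_\ell MC_\ell^T$, that is,
\begin{equation}\label{eq:blocks}
B_{\ell+1,j}=B_{\ell,j}\,MC_\ell^T\quad(j\ne i),\qquad B_{\ell+1,i}=I+C_\ell MC_\ell^T .
\end{equation}
Tracing the block $C_\ell$ back to the start, or to its previous turn, we obtain
\begin{align}
C_\ell&=B_{0,\ell}\,(MC_0^T)\cdots(MC_{\ell-1}^T),&&\ell<r,\label{eq:C1}\\
C_\ell&=(I+C_{\ell-r}MC_{\ell-r}^T)\,(MC_{\ell-r+1}^T)\cdots(MC_{\ell-1}^T),&&\ell\ge r.\label{eq:C2}
\end{align}

Put $\nu=\e/16$. We show by induction that the singular values of $C_\ell$ lie in $[8\nu^{D_\ell},\e^{D_\ell}]$. By the induction hypothesis and $\frac12<c<1$, each factor $MC_m^T$ with $m<\ell$ has its singular values in $[4\nu^{D_m},\e^{D_m}]$.

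In \eqref{eq:C1}, the first factor has its singular values in $[8\nu,\e]$, which gives the claim. In \eqref{eq:C2}, the first factor is a block of $V_{\ell-r+1}$ and so has norm at most $1$. Its smallest singular value is at least $1-\e^2\ge\frac12$. The claim follows, because $\frac12\cdot4^{r-1}\ge8$ for $r\ge3$.

Finally, $\|s_\ell-I\|=\|\Delta\|$ for
\[
\Delta:=u_\ell\rho_i-\rho_iu_\ell=V_\ell MC_\ell^TME_i^T-E_iMC_\ell MV_\ell^T .
\]
Hence $\|\Delta\|\le2\|C_\ell\|\le(2\e)^{D_\ell}$. In the other direction,
\[
\|\Delta\|\ge\|\Delta E_i\|=\|V_\ell MC_\ell^TM-E_iMC_\ell MC_\ell^T\|
\ge c^2\|C_\ell\|(1-\|C_\ell\|)\ge\tfrac18\|C_\ell\|\ge\nu^{D_\ell}.
\]
\end{proof}

\begin{proof}[Theorem \ref{thm:main}]
By Lemma \ref{lem:JW}, each gate of $\G_d$ is realized by at most three gates of $\G\cup\{\mathrm{CNOT}\}$, and by a single gate of $\G$ if $k=1$. We apply Alg.~\ref{alg:compile} to the target $\pi j_1(g)$ with precision $n+k$. By \eqref{eq:lift}, the resulting circuit has error at most $k2^{-n-k}\le2^{-n}$, up to sign. In view of Theorem \ref{thm:reduction} and the cost analysis after it, it only remains to exhibit the ladders.

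(a) Let $k=1$, $\lambda\ge4$ and $\e=2^{-\lambda}$. For $a,f\in SU(2)$, put $b=faf^{-1}$. The conditions $w>0$ and $\e/2<x,y<\e$ in \eqref{eq:frame} define a nonempty open set of pairs $(a,f)$. By density, it contains a pair of words over $\G$, which we fix for each $\lambda$. Then $a$ and $b$ have exactly the same real part.

The rotation $s_{\lambda,\ell}=\pi(v_\ell)$ has distance $2|\im v_\ell|$ from $I$. So Lemma \ref{lem:one} gives \eqref{eq:ladder} with the sequence $R_\ell$. For fixed $\lambda$, the length is $O(2^\ell)=O(R_\ell^{\alpha_4})$.

(b) Let $k=\lfloor3r/2\rfloor$, $\lambda\ge\max\{4,\log_2r\}$ and $\e=2^{-\lambda}$. Since $d-2r\ge2$, there is $F\in\R^{d\times2}$ with $F^TF=I$ and $F^TE_j=0$ for all $j$. The matrix
\[
\tfrac34\e\,(E_0+\dots+E_{r-1})+\bigl(1-\tfrac9{16}r\e^2\bigr)^{1/2}F
\]
has orthonormal columns and therefore equals $fE_0$ for some $f\in SO(d)$. For this $f$, all singular values in Lemma \ref{lem:many} equal $\frac34\e$. By density, the hypothesis of that lemma also holds for some word $f$ over $\G_d$, which we fix for each $\lambda$.

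The words $s_{\lambda,\ell}=s_\ell$ then satisfy \eqref{eq:ladder}. Each step of \eqref{eq:itII} doubles the length and adds a constant. For fixed $\lambda$, the length is thus $O(2^\ell)=O(D_\ell^{\alpha_r})$.

In both cases, the words are written down by the explicit recursions \eqref{eq:itI} and \eqref{eq:itII}, in time polynomial in their length.
\end{proof}

\section{Examples and a further application}
\label{sec:ex}
\subsection{The first words}
Iteration \eqref{eq:itI} begins with
\[
v_1=a^2ba^{-2}b^{-1},\qquad v_2=(a^2ba^{-2}b^{-1})(b^2ab^{-2}a^{-1}).
\]
If $x$ and $y$ are of size $\e$, then $v_\ell-1$ is of size $\e^{R_\ell}$:
\begin{center}
\begin{tabular}{|c|c|c|c|c|c|c|c|c|}\hline
$\ell$&0&1&2&3&4&5&6&7\\ \hline
letters&3&6&12&24&48&96&192&384\\ \hline
order $R_\ell$&1&2&3&6&11&20&37&68\\ \hline
\end{tabular}
\end{center}
These orders are specific to conjugate pairs in $SU(2)$. We make no claim about the lower central series of the free group, which is the subject of \cite{ET,E}.

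\subsection{Dependence on the number of qubits}
Three blocks give $\alpha_3=1.44042\ldots$, the exponent of \cite{Kup}. Iteration \eqref{eq:itI} does better because a quaternion has four components that can take turns. Further blocks give the following exponents, rounded upwards.
\begin{center}
\begin{tabular}{|c|c|c|c|c|}\hline
blocks $r$&4&5&6&8\\ \hline
qubits&1&7&9&12\\ \hline
exponent $\alpha_r$&1.1375&1.0563&1.0255&1.0059\\ \hline
\end{tabular}
\end{center}
The bounds are asymptotic. Condition \eqref{eq:kappa} forces a very small $\beta$, so the constants are far too large for practical use.

\subsection{Almost laws for $SU(2)$}
Thom \cite{Thom} proved that for every $\e>0$ there is a nontrivial word $z$ in the free group $F_2$ with $\|z(g,h)-I\|\le\e$ for all $g,h\in SU(2)$. Elkasapy \cite{E} obtained the error $\exp(-cL^{\vartheta})$ at length $L$ with $\vartheta\approx0.69$. Lemma \ref{lem:one} raises this exponent to $1/\alpha_4=0.8791\ldots$.

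\begin{corollary}
There is $c>0$ such that for every large $L$, some nontrivial word $v\in F_2$ of length at most $L$ satisfies
\[
\|v(g,h)-I\|\le\exp(-cL^{1/\alpha_4})\qquad\text{for all }g,h\in SU(2).
\]
\end{corollary}
\begin{proof}
Take Thom's word $z$ for $\e=\frac1{32}$, and choose $f\in F_2$ that does not commute with $z$. Then $a=z$ and $b=fzf^{-1}$ do not commute, so they freely generate a subgroup of $F_2$. By the lower bound in Lemma \ref{lem:one}, $v_\ell$ is a nontrivial word in $a,b$. Hence it is nontrivial in $F_2$.

For every substitution from $SU(2)$, the values of $a,b$ have the form \eqref{eq:frame} with $w>0$ and $x,y\le\frac1{32}$. The lemma gives $\|v_\ell-I\|\le2|\im v_\ell|\le2^{-R_\ell}$. Take the largest $\ell$ for which the length bound $O(2^\ell)$ is at most $L$, and use $R_\ell\ge\tau_4^{\ell-1}$.
\end{proof}

\section{Conclusions and outlook}
\label{sec:concl}
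Cancelling blocks in turn gives, in contrast to the linearly convergent correction of \cite{Z}, an iteration whose order of convergence is close to $2$. This lowers the Solovay--Kitaev exponent to $1.1375$ for every inverse-closed universal gate set on one qubit. Together with CNOT gates and borrowed qubits, it gives every exponent above $1$.

Three questions are not settled here. First, we do not obtain length exactly $O(n)$. Second, we do not know whether exponents near $1$ are possible on a single qubit without borrowing. Third, both iterations use exact structure, either the symmetries of a conjugate pair in $SU(2)$ or the subgroup $\mathrm{Spin}(d)$. For a generic dense subgroup of $SU(q)$ with $q\ge3$, such as one generated by generic two-qubit gates, we have no improvement over \cite{Kup}.

\appendix
\section{A skew-symmetric matrix as a sum of conjugates}
\begin{lemma}\label{lem:split}
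Let $d\ge3$ be odd and $N=4d(d-1)$. Let $Y,Z\in\R^{d\times d}$ be skew-symmetric, and let $y=y_{ab}\neq0$ be an entry of $Y$ with $|z_{ij}|\le8|y|$ for all $i,j$. Then
\[
Z=\sum_{\nu=1}^N\eta_\nu p_\nu Yp_\nu^T,\qquad\eta_\nu=\pm1,\quad p_\nu\in SO(d).
\]
Each $p_\nu$ is the product of a signed permutation matrix and a rotation of a coordinate plane whose cosine is one of the numbers $z_{ij}/(8y)$.
\end{lemma}
\begin{proof}
Put $J_{ij}=e_ie_j^T-e_je_i^T$ and $H_a=2e_ae_a^T-I$. As $d$ is odd, $H_a\in SO(d)$. The map $Y\mapsto Y-H_aYH_a$ doubles row and column $a$ of a skew-symmetric matrix and annihilates all other entries. Applying it for $a$ and then for $b$ gives
\begin{equation}\label{eq:isolate}
Y-H_aYH_a-H_bYH_b+H_aH_bYH_bH_a=4yJ_{ab}.
\end{equation}
Fix $i<j$ and a third index $f$. Choose a signed permutation matrix $P\in SO(d)$ with $Pe_a=e_i$ and $Pe_b=e_j$. Let $G_\varphi$ be the rotation of the $(j,f)$-plane with $G_\varphi e_j=\cos\varphi\,e_j+\sin\varphi\,e_f$. Then
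\[
(G_{\pm\varphi}P)\,J_{ab}\,(G_{\pm\varphi}P)^T=\cos\varphi\,J_{ij}\pm\sin\varphi\,J_{if}.
\]
Conjugate \eqref{eq:isolate} by $G_\varphi P$ and by $G_{-\varphi}P$, and add the results. For $\cos\varphi=z_{ij}/(8y)$, this expresses $z_{ij}J_{ij}$ as a sum of eight signed conjugates of $Y$. Summation over $i<j$ proves the lemma.
\end{proof}

\end{document}
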